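\documentclass[english]{smfart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\numberwithin{equation}{subsection}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemme}[equation]{Lemma}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\cl}{cl}
\newcommand{\C}{\mathbf{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\g}{\mathfrak{g}}

\title{Isomonodromic families and skeletons of flat connections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We bound the number of parameters of an algebraic isomonodromic family of connections with simple Galois group on curves of genus $g$. Irregular singularities are allowed. Up to an error depending only on the group and on the singularities, this number is at most $2g$, and at most $g$ if the connections are not pull-backs. Both leading terms are optimal. When the second bound is nearly attained, we construct an algebraic surface carrying one flat connection from which almost all the parameters arise by restriction to curves, unless the curves are double covers of curves of small genus.
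\end{abstract}
\maketitle

Take a system of linear differential equations
$$
\frac{dy}{dz}=A(z,t)\,y
$$
on an algebraic curve $C_t$, and let both the curve and the system depend algebraically on a parameter $t\in T$. The family is \textit{isomonodromic} if one can add algebraic equations in the $t$-directions so as to get an integrable system. The monodromy and the Stokes data are then locally constant on a dense open subset of $T$.

There is an obvious source of such families. Fix a flat connection $\N$ on a variety $Y$, let a curve move in $Y$, and restrict $\N$ to it. The collection of the restrictions of $\N$ to curves is its \textit{skeleton}. For $\ell$-adic sheaves over a finite field, Deligne asked whether compatible data on the curves of $Y$ with bounded ramification always form a skeleton \cite{EK12}. Teyssier \cite{Te} proved a local analogue for Stokes torsors, in which an admissibility condition expresses integrability.

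This paper deals with a global version in characteristic $0$ where much less is given. We have curves and connections on them, but \textit{no ambient variety}, hence no intersection points at which compatibilities could be imposed. We show that the size of the family is enough to force the existence of $Y$ and $\N$.

Let $G$ be a connected simple complex group of adjoint type, with Lie algebra $\g$ and dimension $N$. A \textit{$G$-connection} on an irreducible variety is a principal $G$-bundle with a flat algebraic connection on a smooth dense open subset. We use the same letter for its adjoint bundle. It is \textit{full} if its differential Galois group is $G$.

An \textit{isomonodromic family} consists of a smooth projective family $\pi:\cC\to T$ of connected curves of genus $g\geq 2$ over a smooth irreducible variety, and of a $G$-connection $\M$ on $\cC$ whose restriction $\M_t$ to a very general fibre $C_t$ is full. After a generically finite base change, which we always make, the singular points of the $\M_t$ form a union $D$ of $n$ disjoint sections, and the highest slope $s_p$ of the adjoint bundle at $p\in D_t$ is constant along each section. We measure the singularities by
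$$
b:=n+N\sum_{p\in D_t}s_p .
$$
Thus $b=n$ in the regular singular case. The family is \textit{effective} if $T\to M_{g,n}$ is generically finite onto its image. It is \textit{primitive} if a very general $\M_t$ is not the pull-back of a $G$-connection by a map of curves of degree $\geq 2$. For an irreducible $T'\subset T$, we say that the family \textit{comes from $Y$ over $T'$} if there are a dominant rational map $q:\cC_{T'}\dashrightarrow Y$ and a $G$-connection $\N$ on $Y$ with $\M_{|\cC_{T'}}\simeq q^*\N$.

\begin{theorem}\label{bound}
An effective isomonodromic family satisfies $\dim T\leq 2g+b+3N$. If it is primitive, then
$$
\dim T\leq g+b+3N .
$$
In general, a very general point of $T$ lies on a subvariety $T'$ over which the family comes from a curve, and such that $\dim T\leq g+\frac12\dim T'+b+3N$.
\end{theorem}

Branched covers of a fixed curve show that $2g$ is optimal, and ample curves on a ball quotient show that $g$ is optimal, see \ref{examples}. Our main result says that surfaces account for the primitive families close to the bound.

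\begin{theorem}\label{surface}
Consider an effective primitive isomonodromic family, and an integer $\kappa\geq b+3N$ with $g\geq 48N\kappa$. Suppose that $\dim T\geq g-\kappa$ and that the general $C_t$ is not a double cover of a curve of genus $\leq 2\kappa$. Then a very general point of $T$ lies on a subvariety $T'$ of codimension $\leq 14\kappa$ over which the family comes from an algebraic surface.
\end{theorem}

The hypothesis on double covers comes from the equality case of Clifford's theorem. We do not know whether it can be removed.

If the curves already lie on a surface, this is the surface that one recovers. We obtain the following gluing statement, in which the singularities are free to move with the curve.

\begin{theorem}\label{linear}
Let $L$ be a very ample line bundle on a smooth projective surface $X$. There are $\delta>0$ and $d_0$, depending on $X,L,G$, with the following property. Let $d\geq d_0$, and consider an isomonodromic family on curves of $|dL|$ such that $T\to|dL|$ is generically finite onto a subvariety of codimension $\leq\delta d^2$. If $b\leq\delta d^2$, then for very general $t$ the connection $\M_t$ is the restriction of a $G$-connection on $X$.
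\end{theorem}

Let us translate these results for local systems. A Zariski dense representation $\pi_1(C_t\setminus D_t)\to G$ whose conjugacy class has finite orbit under $\pi_1(T)$ extends to the total space after a finite base change, because $G$ has trivial centre. It therefore defines an isomonodromic family. This applies to local systems of geometric origin on a very general fibre. So Theorems \ref{bound} and \ref{surface} bound the subvarieties of $M_{g,n}$ along which such local systems exist, and describe the largest ones.

The closest earlier results are those of Landesman and Litt \cite{LL1,LL2}. They rule out infinite monodromy in rank $O(\sqrt g)$, with no assumption on the group, when $T$ \textit{dominates} $M_{g,n}$. The idea of playing Hodge theory against a Clifford inequality is theirs. Theorem \ref{bound} reaches subvarieties of codimension about $g$, and about $2g$ in the primitive case. In rank two, the structure of flat connections on varieties is known from Corlette--Simpson \cite{CS} and Loray--Pereira--Touzet \cite{LPT16}, and Diarra--Loray \cite{DL} used it to classify algebraic solutions of irregular Garnier systems. For recent work on the analytic loci along which a local system remains a variation of Hodge structure, see \cite{HSYZ,HZ}.

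We now outline the proofs. Harmonic theory provides a foliation $\sF$ on $\cC$ of codimension $\leq 3N$ whose normal bundle has small degree on $C_t$. Think of $C_t$ as a curve moving in the space of leaves of $\sF$. Its normal sheaf there has degree at most $2g-2+b$, and tangent vectors to $T$ are sections of it. As in the work of Arbarello and Cornalba on curves in surfaces \cite{AC}, torsion sections correspond to moving branch points, and Clifford's theorem bounds the others. Near equality, almost all sections lie in a single line subbundle. We show that they form an integrable distribution on $T$, along which the curves sweep out a germ of surface.

The main difficulty is that the leaves of $\sF$ are in general transcendental, so that this germ has no evident meromorphic function. We find such functions on the principal bundle of $\M$, using the simplicity of $G$. A count of sections then makes the germ algebraic.

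\section{Generalities on $G$-connections}

\subsection{Conventions}
Varieties are quasi-projective over $\C$. Foliations are algebraic and may be singular. A point is very general if it is generic over a countable field of definition of all the data. We shrink $T$ freely and set $U:=\cC\setminus D$. Since $G$ is connected, a full connection stays full on a generically finite cover.

The \textit{fibres} of a dominant rational map $q:X\dashrightarrow Y$ are the irreducible components of its very general fibres. We say that $\M$ \textit{descends along $q$} if it is pulled back from the Stein factorization of $q$, that is, from the algebraic closure of $\C(Y)$ in $\C(X)$.

Every foliation is the inverse image, by a rational map $q$ with irreducible general fibre, of a foliation to which no subvariety of positive dimension through a very general point is tangent \cite[\S2]{LPT18}. The foliation by the fibres of $q$ is its \textit{algebraic part}.

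\subsection{Descent}
\begin{lemme}\label{descent}
Let $\M$ be a full $G$-connection on $X$ and let $q:X\dashrightarrow Y$ be dominant. Either $\M$ is full on the fibres of $q$, or $\M$ descends along $q$.
\end{lemme}
\begin{proof}
We can suppose $k=\C(Y)$ algebraically closed in $K=\C(X)$. If $\Pi$ is the principal bundle, $\C(\Pi)/K$ is a Picard--Vessiot extension with group $G$. Let $k'\subset\C(\Pi)$ be the field of functions constant along the horizontal lifts of the fibres. It is stable under $G$ and under the horizontal lifts of projectable vector fields. So $Kk'$ is a $G$-stable differential subfield. As $G$ is simple, it is $K$ or $\C(\Pi)$.

In the first case $k'=k$. Then $\C(\Pi)$ is also a Picard--Vessiot extension for the generic fibre, on which $\M$ is thus full. In the second case, since $k'$ is a field of constants it is linearly disjoint from $K$ over $k$. Hence $\Pi$ is equivariantly birational to $X\times_Y\Pi'$ with $\C(\Pi')=k'$. So $\Pi'$ is generically a $G$-torsor over $Y$, and the projectable horizontal fields give it a flat connection which pulls back to $\M$.
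\end{proof}
In particular, $\M$ descends as soon as its adjoint bundle is reducible on the fibres.

\subsection{Recollection on harmonic bundles}\label{harmonic}
By Mochizuki \cite[Ch.~16]{Mo11}, a semisimple flat algebraic bundle $\M$ on a smooth variety underlies a wild harmonic bundle $(E,\theta,h)$, compatibly with pull-backs and tensor operations. The algebraic sections of $\M$ are its holomorphic sections of moderate growth, and the Higgs bundle $(E,\theta)$ is algebraic. On a suitable normal crossing compactification we have, near each boundary point and after ramification,
\begin{equation}\label{local}
(E,\theta)=\bigoplus_a\,(E_a,\ da+\theta_a).
\end{equation}
Here $a$ runs through the irregular values of $\M$ multiplied by a fixed constant. For $a\neq a'$, the difference $a-a'$ is a unit divided by a non constant monomial. The projectors of \eqref{local} are bounded, and so is $\theta_a(\xi)$ for every logarithmic vector field $\xi$ \cite[\S7.2]{Mo11}. We also use the following standard facts, see \cite{Si}.
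\begin{enumerate}
\item[(H1)] A holomorphic subbundle of $\End E$ commuting with $\theta$ has semi-negative curvature. The norm of a holomorphic endomorphism commuting with $\theta$ is plurisubharmonic, and the endomorphism is flat if this norm is constant.
\item[(H2)] On a compact subset, the norm of a nilpotent Higgs field is bounded in terms of the rank. Hence so is the trace of the monodromy along a fixed loop.
\item[(H3)] The form $\theta$ is closed for the Chern connection, which agrees with the flat connection along $\Ker\theta$. Hence $\Ker\theta$ is a foliation, the image of $\theta$ is flat along it, and the eigenforms of $\theta$ are closed.
\end{enumerate}
Let $\M$ be a full $G$-connection. Its bracket is flat, so $\theta$ takes values in the derivations of $E$, which we identify with $E$. Thus $\Ker\theta$ has codimension $\leq N$.

\begin{lemme}\label{kernel}
If $\theta\neq0$ and the fibres of $q$ are tangent to $\Ker\theta$, then $\M$ descends along $q$.
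\end{lemme}
\begin{proof}
On a fibre the Higgs field vanishes, so $\M$ is regular there. The image of $\theta$ is a non zero abelian, hence proper, subbundle. It is flat along the fibre by (H3). Apply \ref{descent}.
\end{proof}

\subsection{Non nilpotent Higgs fields}
We need a variant of the factorization theorems of Zuo \cite{Zu} and Katzarkov \cite{Ka} which allows irregular singularities. A weak bound is enough, and it has a short proof.

\begin{proposition}\label{factor}
Let $\M$ be a full $G$-connection whose Higgs field is not nilpotent. Then the algebraic part of $\Ker\theta$ has codimension $<N$.
\end{proposition}
\begin{proof}
Choose a smooth projective $S$, generically finite over the compactification in \ref{harmonic}, on which the distinct eigenforms $\lambda_1,\dots,\lambda_r$ of $\theta$ are single valued. We can suppose that the preimage $\Delta$ of the boundary has simple normal crossings. As $\theta$ has trace zero, $2\leq r\leq N$. For $j\geq2$ set $\alpha_j=\lambda_1-\lambda_j$. Let $Z_j\subset S$ be the set of points at which $\alpha_j$ is logarithmic and vanishes as a section of $\Omega^1_S(\log\Delta)$.

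If $\lambda_1$ and $\lambda_j$ belong to different summands of \eqref{local} at some point, then $\alpha_j$ is a nowhere vanishing logarithmic form divided by a monomial near this point. Hence $Z_j$ is closed. The residues of a closed logarithmic form are constant, so $\alpha_j$ is regular near $Z_j$. It restricts to zero on each component of $Z_j$.

Let $S_j\subset S$ be the open set where $\alpha_j$ is regular. There are a connected commutative algebraic group $P$, an invariant form $\omega$ and a morphism $u:S_j\to P$ with $\alpha_j=u^*\omega$, see \cite{FW}. Indeed, one can find an extension $P$ of the quasi-Albanese variety of $S_j$ by $\mathbf G_a$, and an $\omega$ equal to $dx$ on $\mathbf G_a$, such that $\omega-\alpha_j$ has no periods on the induced $\mathbf G_a$-torsor over $S_j$. The zero locus of a primitive is then a section of this torsor.

Divide $P$ by the largest connected subgroup on which $\omega$ vanishes. If $W$ is a component of $Z_j$, the subgroup generated by $u(W)-u(W)$ is the image of a power of $W$, so $\omega$ vanishes on it. Thus $u(Z_j)$ is finite. Since $\alpha_j\neq0$, the map $u$ is not constant. Composing it with a suitable rational function on $P$ gives a non constant rational function $f_j$ on $S$ which is regular near $Z_j$ and takes finitely many values on $Z_j$. Hence the closure of a fibre $F$ of $(f_2,\dots,f_r)$ misses all the $Z_j$.

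Let $\varpi$ be the projector onto the generalized eigenspace of $\lambda_1$. It is holomorphic off $\Delta\cup\bigcup Z_j$, and bounded near every point outside $\bigcup Z_j$. To see this, let $E_a$ be the summand containing $\lambda_1$. Choose a logarithmic vector field $\xi$ such that $\alpha_j(\xi)\neq0$ at the point, for all the other $\lambda_j$ occurring in $E_a$. Then $\varpi$ is the projector onto $E_a$ followed by a spectral projector of the bounded operator $\theta_a(\xi)$, for an eigenvalue which stays away from the others.

A bounded plurisubharmonic function on $F\setminus\Delta$ is constant. By (H1), $\varpi$ is flat on $F$, and it is algebraic because it is bounded. By \ref{descent}, the pull-back of $\M$ to $S$ descends along $(f_2,\dots,f_r)$. So $\theta$ vanishes on $F$, which has codimension $\leq r-1<N$.
\end{proof}

\section{The foliation of an isomonodromic family}

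\subsection{Statement}
Fix an isomonodromic family. We view a foliation $\sF$ on $\cC$ as a saturated subsheaf of $T_{\cC}(-\log D)$. We denote by $I(\sF)$ the restriction of $T_{\cC}(-\log D)/\sF$ to a general fibre $C_t$. It is a vector bundle.

If $\M$ is regular on $U$, its \textit{conjugates} are the regular connections obtained by applying an automorphism of $\C$ to its monodromy. We write VHS for polarizable complex variation of Hodge structure. The Hodge filtration of a VHS is algebraic.

\begin{proposition}\label{foliation}
There is a foliation $\sF$ on $\cC$ of codimension $\leq3N$, to which the general $C_t$ is not tangent, such that $\deg I(\sF)\leq b-n$ and one of the following holds.
\begin{enumerate}
\item[(A)] $\sF$ is the foliation by the fibres of a rational map along which $\M$ descends.
\item[(B)] $\M$ is regular, and $\sF=\Ker\theta_1\cap\Ker\theta_2\cap\Ker\theta_3$. Here the $\theta_v$ are the Higgs fields of three conjugates $\M^v$ whose adjoint bundles are pairwise non isomorphic non unitary VHS.
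\item[(C)] $\M$ is regular, $G\neq\PGL_2$, and $\sF=\Ker\theta\cap\Ker\eta$. Here $\eta$ is a closed multivalued algebraic $1$-form which is non zero on $C_t$. Either $\M$ is a non unitary VHS with Higgs field $\theta$, or $\theta$ is a closed $\M$-valued algebraic $1$-form which is non zero on $C_t$.
\end{enumerate}
\end{proposition}

\subsection{A degree estimate}\label{degree}
Let $\sF$ be the kernel of a $1$-form $\vartheta$ with values in a hermitian bundle, and let $r$ be its codimension. Suppose that the induced metric on $I(\sF)$ has semi-negative curvature outside a finite subset of $C_t$. Suppose also that $|\vartheta(\xi)|=O(|z|^{-s_p})$ for logarithmic $\xi$ near each $p\in C_t$, where $z$ is a coordinate at $p$ and $s_p=0$ for $p\notin D_t$. Then
\begin{equation}\label{estimate}
\deg I(\sF)\leq r\sum s_p .
\end{equation}
Indeed, if $e$ generates $\det I(\sF)$ at $p$, the function $\log|e|+rs_p\log|z|$ is subharmonic and bounded above on a punctured neighbourhood. It extends subharmonically across $p$, and the Poincar\'e--Lelong formula gives \eqref{estimate}.

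The estimate applies to the Higgs field of $\M$, by \eqref{local} and (H1), because $\theta\wedge\theta=0$. It applies with $s_p=0$ to the Higgs field of any regular full connection on $U$, to logarithmic forms with values in the canonical extension of a unitary local system, to multivalued logarithmic forms, and to direct sums of these.

\begin{lemme}\label{algpart}
If $\sF$ is the algebraic part of $\sF_0$, then $\deg I(\sF)\leq\deg I(\sF_0)$.
\end{lemme}
\begin{proof}
Write $\sF_0=q^{-1}\sE$, where $q:\cC\dashrightarrow Y$ defines $\sF$ and $Y$ is smooth and projective. Only finitely many divisors are sent by $q$ into codimension $\geq2$, and after blowing up $Y$ there is none. A general $C_t$ then avoids the indeterminacy locus of $q$, and its image avoids the singularities of $\sE$. So the kernel of $I(\sF)\to I(\sF_0)$ is a subsheaf of full rank of $q^*\sE_{|C_t}$. Its degree is at most $-K_{\sE}\cdot q_*C_t$.

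By Campana--P\u aun \cite{CP}, a foliation whose canonical class is not pseudo-effective is tangent to a rational curve through a general point. Hence $K_{\sE}$ is pseudo-effective. The curves $q(C_t)$ cover $Y$, so $K_{\sE}\cdot q_*C_t\geq0$.
\end{proof}

\subsection{Proof of \ref{foliation}: the irregular and the non rigid cases}
Note that in case (A) the general $C_t$ is never tangent to $\sF$, since $\M_t$ is full.

If $\M$ is irregular on $U$, its Higgs field $\theta$ is not nilpotent by \eqref{local}. Let $\sF$ be the algebraic part of $\Ker\theta$. By \ref{kernel}, \ref{factor}, \eqref{estimate} and \ref{algpart}, it satisfies (A) and the required bounds.

From now on $\M$ is regular, with Zariski dense monodromy $\rho:\pi_1(U)\to G$. We call $\rho$ \textit{rigid} if its conjugacy class is open in $\Hom(\pi_1(U),G)$. Suppose it is not. Then the adjoint trace of some loop is non constant on an irreducible component through $\rho$. Choose a very general $\rho'$ in this component at which this trace is large. It is Zariski dense, $\Ker\rho'\subset\Ker\rho$, and its Higgs field $\theta'$ is not nilpotent by (H2).

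Let $\sF$ be the algebraic part of $\Ker\theta'$. As above, it satisfies the required bounds, and $\rho'$ is trivial on its general leaves. So is $\rho$, and (A) holds by \ref{descent}.

\subsection{Proof of \ref{foliation}: the rigid case}
A rigid $\rho$ can be defined over a number field. Its conjugates are rigid, so they underlie VHS, by \cite[Lemma 4.5]{Si} and \cite[\S10]{Mo06}.

Suppose first that the adjoint traces of $\rho$ are algebraic integers. As $\rho$ has infinite image, some conjugate is not unitary. If there are three non isomorphic such conjugates, take $\sF$ as in (B). The degree bound is \eqref{estimate}, and $\theta_1$ does not vanish on $C_t$ by \ref{kernel}.

Otherwise, let $\sF$ be the intersection of the kernels of the Higgs fields of the one or two non unitary conjugates. By the argument of \cite[Theorem 5]{Si}, some direct sum of all the conjugates, with multiplicities, underlies a polarizable integral variation of Hodge structure. The foliation $\sF$ is the kernel of the differential of its period map. This map is an algebraic morphism followed by a closed immersion \cite[Theorem 1.1]{BBT}. So $\sF$ is defined by a rational map. By \ref{kernel} a conjugate of $\rho$ is trivial on its fibres, hence so is $\rho$. With \eqref{estimate}, this gives (A).

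Suppose now that some trace is not integral. Simpson's integrality conjecture predicts that this does not happen, but we do not assume it. There is a $p$-adic field $K$ such that $\rho:\pi_1(U)\to G(K)$ is unbounded. The pluriharmonic map to the Bruhat--Tits building gives a closed multivalued logarithmic $1$-form $\eta$, whose values span a space of dimension at most the rank of $G$. It vanishes on a fibre of a rational map if and only if $\rho$ is bounded on that fibre. For these facts, see \cite[Theorem A]{BDDM}, \cite[Theorems A--C]{DM} and \cite{CDY}.

A normal subgroup $\Gamma\subset\pi_1(U)$ with Zariski dense image has unbounded image. Otherwise, by Burnside's theorem, its image would span a lattice in $\End\g_K$. This lattice is normalized by $\rho(\pi_1(U))$, which would then be bounded. In particular, $\eta$ does not vanish on $C_t$.

If $G=\PGL_2$, then $\rho$ factors through an orbicurve on a generically finite cover of $U$, because it is not integral \cite{CS,LPT16}. So $\sF=\Ker\eta$ has algebraic leaves of codimension one. On them $\rho$ is bounded, hence not Zariski dense. Thus (A) holds by \ref{descent} and \eqref{estimate}.

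Let $G\neq\PGL_2$. If $\rho$ is not unitary, we get (C) from its Higgs field. Suppose that $\rho$ is unitary. The representations with quasi-unipotent monodromy at infinity are Zariski dense in $\Hom(\pi_1(U),G)$ \cite{EK23}, so $\rho$ is one of them. Klevdal and Patrikis \cite{KP}, extending Esnault--Groechenig \cite{EG}, show that such a Zariski dense representation is integral if $H^1(U,\M)=0$. Hence $H^1(U,\M)\neq0$.

Hodge theory for the real unitary local system $\M$ \cite{Ti} then gives a non zero closed logarithmic form $\theta$ with values in its canonical extension. If $\theta$ vanished on $C_t$, we could write $\theta=\sum a_i\,dt_i$ with the $a_i$ flat along $C_t$. This is impossible, as $\M_t$ has no non zero flat section. So (C) holds. In both cases the degree bound is \eqref{estimate}, and \ref{foliation} is proved.

\section{From foliations to varieties}

\subsection{The setting}\label{setting}
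Let $H$ be a foliation on $T$ and $\sH=\pi^{-1}H$. Let $\sG\subset\sH$ be a foliation of corank $e\in\{1,2\}$ in $\sH$, to which the general $C_t$ is not tangent. If $e=2$, the quotient of $H_t\otimes\cO_{C_t}$ by the saturation of the image of $\sG$ is a line bundle $\Lambda_{\sG}$. \textit{We then assume that $\deg\Lambda_{\sG}>0$.}

Fix a very general $t\in T$. Let $T_0$ be a small polydisc around $t$ in its $H$-leaf, and let $T'$ be the Zariski closure of $T_0$. The next lemma is a count of sections in the style of Andreotti \cite{An} and Bost \cite{Bo}.

\begin{lemme}\label{count}
Let $q:\cC\dashrightarrow Z$ be a rational map to a projective variety which is constant along $\sG$. Then the dimension of the closure $Y$ of $q(\cC_{T'})$ is the generic rank of $dq_{|\sH}$. In particular $\dim Y\leq e$.
\end{lemme}
\begin{proof}
The map $q$ is holomorphic on the connected manifold $\cC_{T_0}$, whose image is Zariski dense in $Y$. So $\dim Y$ is at least the rank.

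If $q$ is constant on $C_t$, it factors through $T$, and its differential kills the images in $H_t$ of the $\sG_x$ for general $x\in C_t$. These span $H_t$: this is clear if $e=1$, and it follows from $\deg\Lambda_{\sG}>0$ if $e=2$. So $Y$ is a point. If $q$ is not constant on $C_t$ and has rank one on $\sH$, then $Y=q(C_t)$.

It remains to show that $\dim Y\leq2$ when $e=2$. Filter $H^0(Y,\cO(k))$ by the order of vanishing along $C_t$ of the pull-back to $\cC_{T_0}$. Near a general point of $C_t$, the map $q$ factors through the local space of leaves of $\sG$. This is a surface, in which $C_t$ has an equation $w=0$. The form $dw$ generates the subbundle $\Lambda_{\sG}^{-1}$ of the conormal bundle $H_t^\vee\otimes\cO_{C_t}$. Hence the $j$-th graded piece of the filtration embeds in
$$
H^0(C_t,\,q^*\cO(k)\otimes\Lambda_{\sG}^{-j}).
$$
This space has dimension $O(k)$, and it vanishes unless $j=O(k)$. So $h^0(Y,\cO(k))=O(k^2)$.
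\end{proof}

\subsection{Descent along the leaves}
\begin{proposition}\label{algebraize}
In the setting of \ref{setting}, suppose that $\sG$ is contained in the foliation $\sF$ of \ref{foliation}. Then there is a rational map $q$ on $\cC$, constant along $\sG$, such that $\M_{|\cC_{T'}}$ descends along $q_{|\cC_{T'}}$. In particular, over $T'$ the family comes from a variety of dimension $\leq e$.
\end{proposition}
\begin{proof}
The last assertion follows from the first and \ref{count}. In case (A), take the map defining $\sF$. In case (B), let $\Pi\to U$ be the product of the principal bundles of the $\M^v$, with group $\mathbf G=G^3$. In case (C), let $\Pi$ be the principal bundle of $\M^1:=\M$, with group $\mathbf G=G$. Denote by $\tilde\sG\subset\tilde\sH$ the horizontal lifts of $\sG\subset\sH$ to $\Pi$.

\smallskip
\textit{Step 1: first integrals.} For each $v$ we have an equivariant rational map $\Phi_v$ from $\Pi$ to a variety of non trivial flags in $\g$, constant along $\tilde\sG$. For a VHS it is the Hodge filtration, and the kernel of its horizontal differential is $\Ker\theta_v$. In the remaining case, $\theta$ is a closed $\g$-valued form on $\Pi$, and we take the subspace $\theta(\tilde\sH)$, of dimension $1$ or $2$. It is constant along $\tilde\sG$ because $\gamma(\theta(\xi))=\theta([\gamma,\xi])$ for $\gamma\in\tilde\sG$ and $\xi\in\tilde\sH$.

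Let $\mathcal K\subset\C(\Pi)$ be the field of all rational functions constant along $\tilde\sG$. Let $W$ be a model of $\mathcal K$ on which $\mathbf G$ acts regularly. The $\Phi_v$ factor through $W$.

Choose $x_1,\dots,x_{e'}\in\mathcal K$ whose differentials on $\tilde\sH$ form a basis of the span of $d\mathcal K_{|\tilde\sH}$. We have $e'\leq e$. For $y\in\mathcal K$, write $dy=\sum c_i\,dx_i$ on $\tilde\sH$. Taking Lie derivatives along $\tilde\sG$ shows that $c_i\in\mathcal K$. The derivations $y\mapsto c_i$ thus span a $\mathbf G$-invariant foliation $\sH_W$ of rank $e'$ on $W$, onto which $\tilde\sH$ projects.

\smallskip
\textit{Step 2: infinitesimal symmetries.} For general $w\in W$, let $\mathfrak a_w$ be the space of elements of the Lie algebra of $\mathbf G$ whose vector field is tangent to $\sH_W$ at $w$. These vector fields preserve $\sH_W$. So if one of them is tangent to a leaf at a point, it is tangent to it everywhere. Hence $w\mapsto\mathfrak a_w$ is equivariant and constant along $\sH_W$. It defines a subbundle $\mathfrak a\subset\bigoplus\M^v$ which is flat along $\sH$, and in particular along $C_t$.

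The $\M^v_t$ are irreducible, and they are pairwise non isomorphic. Indeed, as $\Hom_G(\Lambda^2\g,\g)$ is a line, an isomorphism between two of them would have exactly one non zero multiple preserving the brackets. This multiple would be invariant under $\pi_1(U)$. We deduce that $\mathfrak a$ is a sum of some of the $\M^v$. We claim that we can suppose $\mathfrak a=0$.

In case (B), suppose that $\mathfrak a$ contains $\M^1$. The vector fields of the first factor are tangent to $\sH_W$. They are not all zero since they move $\Phi_1$, and they kill $\Phi_2$ and $\Phi_3$. So $(\Phi_2,\Phi_3)$ has rank $\leq1$ on $\tilde\sH$. This means that
$$
\sG'=\sH\cap\Ker\theta_2\cap\Ker\theta_3
$$
has corank one in $\sH$. Start again with $\sG'\supset\sG$, using only $\M^2$ and $\M^3$. If the new $\mathfrak a$ were non zero, the same argument would show that $\theta_2$ or $\theta_3$ vanishes on $\sH$, hence on $C_t$. This is excluded by \ref{kernel}.

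In case (C), suppose that $\mathfrak a=\M$. Then $\g$ acts non trivially on the leaves of $\sH_W$, so the stabilizer of a general point has codimension $1$ or $2$. Since $\g\neq\mathfrak{sl}_2$, this forces $\g=\mathfrak{sl}_3$ and $e'=e=2$, with a parabolic stabilizer. The stabilizer therefore contains an element acting as the identity on the tangent plane to the leaf. So $\sH_W$ carries no non zero $G$-invariant symmetric differential of positive degree.

On the other hand, some elementary symmetric function $\sigma$ of the values of $\eta$ is a rational symmetric differential on $\cC$ which is non zero on $C_t$. It is locally a polynomial in differentials of functions constant along $\sG$. Its restriction to $\tilde\sH$ is thus a polynomial in $dx_1,dx_2$ with coefficients in $\mathcal K$, and it is $G$-invariant. This contradiction proves the claim.

\smallskip
\textit{Step 3: descent.} By Rosenlicht's theorem, we can shrink $W$ so that there is a geometric quotient $W\to Z$. Since $\mathfrak a=0$, we can also suppose that the stabilizers are finite, that $\sH_W$ is regular, and that it meets the tangent spaces to the orbits trivially. The induced map $q:\cC\dashrightarrow Z$ is constant along $\sG$ and has rank $e'$ on $\sH$. By \ref{count}, the closure $Y$ of $q(\cC_{T'})$ in $Z$ has dimension $e'$.

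The preimage $W_Y\subset W$ of $Y$ is irreducible of dimension $e'+\dim\mathbf G$. The image of $\Pi_{|T_0}$ has the same dimension and is tangent to $\sH_W$. Hence $\sH_W$ is tangent to $W_Y$, where it is generically complementary to the orbits. It is therefore the kernel of a flat connection form on $W_Y$. Pulling this form back gives a flat rational connection $\nabla'$ on $\Pi_{|T'}$.

By construction $\nabla'$ agrees with the given connection $\nabla$ along the fibres of $\pi$. So $\nabla'-\nabla=\sum a_i\,dt_i$. As both connections are flat, the $a_i$ are sections of $\bigoplus\M^v$ which are flat along these fibres. They vanish, and $\nabla'=\nabla$.

Consequently, the horizontal lift of a vector tangent to a fibre of $q_{|\cC_{T'}}$ is sent to a vector tangent both to $\sH_W$ and to an orbit, that is, to zero. The flags $\Phi_v$ are thus flat along the fibres of $q_{|\cC_{T'}}$. So the monodromy of a conjugate of $\M$ is reducible on these fibres. The same holds for the regular connection $\M$, and we conclude by \ref{descent}.
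\end{proof}

\section{Vector bundles close to the Clifford bound}

\subsection{Line bundles}
Let $C$ be a smooth projective curve of genus $g\geq2$. For a line bundle $A$, set $\cl(A)=\deg A-2h^0(A)+2$. If $h^0(A)>0$, the theorems of Clifford and Riemann--Roch give
\begin{equation}\label{clifford}
\cl(A)\geq\min(0,\,2g-\deg A).
\end{equation}
The following is a form of a lemma of Castelnuovo, compare \cite[\S5]{Be}.

\begin{lemme}\label{gap}
Let $\gamma\geq0$, and suppose that $C$ is not a double cover of a curve of genus $\leq\gamma/2$. If $h^0(A)>0$ and $\cl(A)\leq\gamma$, then $\deg A\leq3\gamma+2$ or $\deg A\geq2g-4-3\gamma$.
\end{lemme}
\begin{proof}
If $A$ is not special, then $\deg A=2g-\cl(A)\geq2g-\gamma$. Otherwise, by Serre duality, we can suppose $\deg A\leq g-1$. It is enough to prove that $r=h^0(A)-1$ is at most $\gamma+1$. We can suppose that $r\geq2$ and that $A$ has no base point. Its degree $a$ satisfies $2r\leq a\leq2r+\gamma$. Let $k$ be the degree of $C$ over its image in $\mathbf P^r$.

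If $k\geq3$, then $a\geq3r$. If $k=1$, the general position theorem gives $h^0(A^2)\geq3r$ \cite[Ch.~III]{ACGH}, while $h^0(A^2)\leq a+1$ by \eqref{clifford}. In both cases $r\leq\gamma+1$.

If $k=2$, the normalization of the image has genus $g'>\gamma/2$, and carries a linear series of degree $a/2$ and dimension $r$. As $a/2-r<g'$, this series is special. So $a/2\geq2r$, and $r\leq\gamma/2$.
\end{proof}

\subsection{Higher rank}
\begin{proposition}\label{bundles}
Let $R\geq2$ and $\beta\geq0$. Let $B$ be a vector bundle on $C$ of rank $\leq R$ and degree $\leq2g-2+\beta$, generically generated by $V\subset H^0(B)$.
\begin{enumerate}
\item We have $\dim V\leq\frac12(\deg B+\beta)+R$.
\item Let $\kappa\geq\beta+R$ be an integer with $g\geq16R\kappa$. Suppose that $\dim V\geq g-\kappa$ and that $C$ is not a double cover of a curve of genus $\leq2\kappa$. Then $B$ has a unique line subbundle $\Lambda$ of degree $>13\kappa$. Every subbundle of $B/\Lambda$ has degree $\leq13\kappa$, and $V\cap H^0(\Lambda)$ has codimension $\leq14\kappa$ in $V$.
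\end{enumerate}
\end{proposition}
\begin{proof}
Saturating sections of $V$ one after the other, we get a filtration of $B$ whose quotients $A_1,A_2,\dots$ are line bundles with a non zero section. Their degrees are non negative and add up to $\deg B$. By \eqref{clifford}, every partial sum of the $\cl(A_i)$ is $\geq-\beta$. Moreover
$$
\sum\cl(A_i)\leq\deg B-2\dim V+2R .
$$
This gives (1). Under the hypotheses of (2), it gives $\cl(A_i)\leq4\kappa$ for every $i$.

Since $\dim V>R(12\kappa+3)$, we can start the filtration with a section vanishing at $12\kappa+3$ points. By \ref{gap}, the subbundle $\Lambda=A_1$ then has degree $\geq2g-4-12\kappa>13\kappa$. Hence
$$
\deg(B/\Lambda)\leq\beta+12\kappa+2\leq13\kappa .
$$
The quotients of $B/\Lambda$ are generically generated, so they have non negative degree. This gives the bound on its subbundles, and the uniqueness of $\Lambda$. Finally $h^0(B/\Lambda)\leq\deg(B/\Lambda)+R\leq14\kappa$.
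\end{proof}

\section{Proofs of the theorems}

\subsection{The normal sheaf}\label{normal}
Let $\sF'$ be a foliation on $\cC$ of codimension $\leq R$, to which the general $C_t$ is not tangent, and such that $\deg I(\sF')\leq\beta-n$. Let $V$ be the tangent space of $T$ at a general point $t$. The differential of $\pi$ gives an exact sequence
$$
0\longrightarrow\sF'_{|C_t}\longrightarrow V\otimes\cO_{C_t}\longrightarrow\tilde B\longrightarrow0 .
$$
We have
$$
\deg\tilde B=\deg I(\sF')+2g-2+n\leq2g-2+\beta .
$$
Let $B$ be the quotient of $\tilde B$ by its torsion. It has rank $\leq R$. The section of $B$ defined by $\xi\in V$ vanishes at a general $x\in C_t$ if and only if $\xi$ lifts to $\sF'_x$. All these objects are defined over the function field of $T$.

\subsection{Proof of Theorem \ref{bound}}\label{proofbound}
Apply \ref{normal} to the foliation $\sF$ of \ref{foliation}, with $R=3N$ and $\beta=b$. A vector in the kernel of $V\to H^0(\tilde B)$ lifts to a section of $T_{\cC}(-\log D)$ along $C_t$, so its Kodaira--Spencer class vanishes. Since the family is effective, $V\to H^0(\tilde B)$ is injective. Hence
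$$
\dim T\leq h^0(\tilde B)\leq\deg\tilde B+3N\leq2g+b+3N .
$$

Let $H$ be the kernel of $V\to H^0(B)$, let $h$ be its dimension, and let $\tau$ be the length of the torsion of $\tilde B$. Then $h\leq\tau$. By \ref{bundles}(1),
$$
\dim T-h\leq\tfrac12(2g-2+2b-\tau)+3N ,
$$
so that $\dim T\leq g+h/2+b+3N$.

A rational vector field on $T$ belongs to $H$ if and only if it lifts to a rational section of $\sF$. So $H$ is a foliation, and $\sG=\sF\cap\pi^{-1}H$ has corank one in $\pi^{-1}H$. By \ref{algebraize}, over the Zariski closure $T'$ of a very general leaf, the family comes from a variety $Y$ of dimension $\leq1$. It is a curve since $\M_t$ is full, and $\dim T'\geq h$.

If the family is primitive, $C_t\dashrightarrow Y$ is birational for very general $t\in T'$. It identifies $D_t$ with the singular locus of the connection on $Y$. So $T'\to M_{g,n}$ is constant, $T'$ is a point, and $h=0$. Theorem \ref{bound} is proved.

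\subsection{Integrability}
\begin{lemme}\label{integrable}
In the situation of \ref{normal}, suppose that $V\to H^0(B)$ is injective and that the hypotheses of \ref{bundles}(2) hold. Then $H=V\cap H^0(\Lambda)$ defines a foliation on $T$ of codimension $\leq14\kappa$. Moreover $\sG=\sF'\cap\pi^{-1}H$ satisfies the conditions of \ref{setting} with $e=2$.
\end{lemme}
\begin{proof}
By uniqueness, $\Lambda$ is defined over the function field of $T$, so $H$ is an algebraic distribution. The bracket induces a linear map
$$
\Omega:\textstyle\bigwedge^2H_t\longrightarrow V/H_t\subset H^0(B/\Lambda).
$$
Let $x\in C_t$ be general, and let $\xi,\xi'\in H_t$ vanish at $x$. They lift to vectors at $x$ which extend to local sections of $\sF'\cap\pi^{-1}H$. The bracket of these sections lies in $\sF'$. Its value at $x$ thus projects to an element of $V$ which vanishes at $x$. This element represents $\Omega(\xi,\xi')$, because the bracket tensor of $\pi^{-1}H$ is the pull-back of $\Omega$. So $\Omega(\xi,\xi')$ vanishes at $x$.

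Set $m=\dim H_t\geq g-15\kappa$. Since $\Lambda$ is a line bundle, evaluation at $m$ general points is an isomorphism on $H_t$. Let $\xi_1,\dots,\xi_m$ be the dual basis. Then $\Omega(\xi_i,\xi_j)$ has at least $m-2>13\kappa$ zeros. As $B/\Lambda$ has no line subbundle of degree $>13\kappa$, we get $\Omega=0$. Hence $H$ is integrable.

The image of $\sG$ in $H_t\otimes\cO_{C_t}$ is generically the kernel of the evaluation map to $\Lambda$. So $\sG$ has corank two in $\pi^{-1}H$, and $\Lambda_{\sG}$ is the subsheaf of $\Lambda$ generated by $H_t$. It has $m\geq2$ independent sections, hence positive degree.
\end{proof}

\subsection{Proof of Theorem \ref{surface}}
Take $\sF'=\sF$, $R=3N$ and $\beta=b$. The family is primitive, so $V\to H^0(B)$ is injective by \ref{proofbound}. By \ref{integrable} and \ref{algebraize}, a very general point lies on a subvariety $T'$ of codimension $\leq14\kappa$ over which the family comes from a variety $Y$ of dimension $\leq2$. We have $\dim T'>0$. As at the end of \ref{proofbound}, this prevents $Y$ from being a curve. So $Y$ is a surface.

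\subsection{Proof of Theorem \ref{linear}}
Let $\iota:\cC\to X$ be the tautological map, and set $\sF'=\sF\cap\Ker d\iota$. Since $\Omega^1_X\otimes L^2$ is globally generated, every subsheaf of $T_{X|C_t}$ has degree $\leq4L\cdot C_t$. The kernel of $I(\sF')\to I(\sF)$ is such a subsheaf. So \ref{normal} applies with
$$
R=3N+2,\qquad\beta=b+4L\cdot C_t .
$$
The injection of $V$ into the sections of the normal bundle of $C_t$ in $X$ factors through $H^0(B)$. Thus $V\to H^0(B)$ is injective.

Both $g$ and $\dim|dL|$ are equal to $\frac12L^2d^2+O(d)$. Set $\kappa=\lceil3\delta d^2\rceil$. For $\delta$ small and then $d$ large, we have $\kappa\geq\beta+R$, $g\geq16R\kappa$ and $\dim T\geq g-\kappa$. Suppose that $C_t$ is a double cover of a curve of genus $\leq2\kappa$. A general pencil in $|L|$ does not factor through this cover. The Castelnuovo--Severi inequality then gives $g\leq4\kappa+L\cdot C_t\leq5\kappa$, which is false.

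So \ref{integrable} applies. Let $T'$ and $q$ be given by \ref{algebraize}. The map $(q,\iota)$ is constant along $\sG$, and $\iota$ is dominant on $\cC_{T'}$. By \ref{count}, over $T'$ the family comes from a smooth projective surface $Y$ with a generically finite morphism $Y\to X$ through which $\iota$ factors.

Suppose that $Y\to X$ has degree $\geq2$. For general $t\in T'$, the curve $C_t$ lifts isomorphically to a curve $C'_t\subset Y$. Adjunction and the bound $-K_X\cdot C_t\leq4L\cdot C_t$ give $C_t^2\leq2g+\kappa$. By the Hodge index theorem,
$$
(C'_t)^2\leq\tfrac12C_t^2\leq g+\tfrac12\kappa .
$$
Applying \eqref{clifford} to the normal bundle of $C'_t$ gives $\dim T'\leq g/2+\kappa/4+1$. This contradicts $\dim T'\geq g-15\kappa$.

Hence $Y\to X$ is birational, and $\M_t$ extends to $X$ for very general $t\in T'$. Such a point is very general in $T$, and any two very general points of $T$ are conjugate under an automorphism of $\C$ fixing the data. Theorem \ref{linear} follows.

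\subsection{The bounds are sharp}\label{examples}
Fix a full $G$-connection without singularities on a curve of genus $2$, and pull it back to the double covers of genus $g$ of this curve. This gives an effective family with $b=0$ and $\dim T=2g-6$.

Now let $X=\Gamma\backslash\mathbf B^2$ be a smooth compact ball quotient, with its uniformizing $\PGL_3$-connection. Restrict it to the smooth curves of $|dL|$, for $L$ very ample. The restrictions are full, by the theorems of Lefschetz and Borel. The family is effective because $\Omega^1_X$ is ample.

It is also primitive. Indeed, suppose that the connection on $C_t$ is pulled back by $C_t\to C'$. The monodromy group $\Gamma'$ on $C'$ contains $\Gamma$ with finite index, so it is a lattice. By uniqueness of harmonic maps, $C_t\to\Gamma'\backslash\mathbf B^2$ factors through $C'$. There are countably many such $\Gamma'$, and a very general $C_t$ maps birationally onto its image in each $\Gamma'\backslash\mathbf B^2$. So $C_t\to C'$ has degree one. For this family, $b=0$ and $\dim T=g-O(\sqrt g)$.

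\end{document}
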